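# Pfaffian tau functions and Novikov's conjecture for Prym varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shiota showed that the KP equation singles out Jacobians among principally polarized abelian varieties. The first equation of the Pfaff lattice is the KP equation with a product of two neighbouring tau functions on its right-hand side. We prove that this one equation singles out Prym varieties. We assume that the singular locus of the theta divisor has codimension at least six, as it does for the general Prym variety, and that the first flow is not confined to a proper abelian subvariety. The main step is that, for theta functions, the first equation of the Pfaff lattice implies the second.

## 1. Introduction

The hierarchy now called the Pfaff lattice goes back to Jimbo and Miwa [JM] and to Hirota and Ohta [HO]. Adler, Shiota and van Moerbeke [ASvM] obtained its tau functions as square roots of Toda lattice tau functions. Van de Leur and Orlov [LO] traced this relation to a factorization in the Clifford algebra and extended it to the large BKP hierarchy.

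For quasi-periodic solutions the same relation is a theorem of Mumford [M]: the theta function of the Jacobian of an unramified double cover restricts to the square of the theta function of its Prym variety. In this way Prym varieties give solutions of the Pfaff lattice [ASvM, §6.2]. Here we study the converse, using only the first equation of the hierarchy. We begin by recalling the determinantal case.

**The KP equation and Jacobians.** Let $X=\mathbb C^g/\Lambda$, with $\Lambda=\mathbb Z^g+B\mathbb Z^g$, be a principally polarized abelian variety. Let $\theta$ be its Riemann theta function and $\Theta$ the zero divisor of $\theta$. Given vectors $U_1,U_2,U_3$, write $D_i$ for the Hirota derivative along $U_i$. Novikov conjectured, and Shiota [S1] proved, that an indecomposable $X$ is a Jacobian if and only if
$$(D_1^4+3D_2^2-4D_1D_3+c)\,\theta\cdot\theta=0$$
for some $U_1\ne0$, $U_2$, $U_3$ and $c$.

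**The Pfaff lattice.** Its first two equations are
$$(D_1^4+3D_2^2-4D_1D_3)\,\tau_n\cdot\tau_n=24\,\tau_{n+1}\tau_{n-1},\tag{1}$$
$$(D_1^3+3D_1D_2+2D_3)\,\tau_{n-1}\cdot\tau_n=0.\tag{2}$$
Equation (1) does not imply (2), since it can be solved recursively starting from generic functions $\tau_0,\tau_1$.

Put $\theta^b(z)=\theta(z+b)$ and take
$$\tau_n=e^{Q(n,t)}\,\theta(z-na+t_1U_1+t_2U_2+t_3U_3),$$
where $Q$ is a linear combination of $n^2$, $t_1t_3$ and the $nt_i$. Then (1) becomes
$$(D_1^4+3D_2^2-4D_1D_3+c)\,\theta\cdot\theta=\kappa\,\theta^a\theta^{-a}.\tag{3}$$

**A relation between the Pfaff lattice and Prym varieties.** Call a vector *generating* if it is not tangent to a proper abelian subvariety of $X$. If $X$ is simple, every nonzero vector is generating.

Call $(\tilde C,\sigma)$ an *admissible pair* if $\tilde C$ is an irreducible curve with at most nodes and $\sigma$ is an involution whose fixed points are exactly the nodes, with both branches preserved at each node. Smooth unramified double covers are the main case. The others are limits of these, and their Prym varieties are still principally polarized [B].

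**Theorem.** *Suppose that $g\ge 6$ and*
$$\dim\operatorname{Sing}\Theta\le g-6.\tag{4}$$
*Then $\theta$ satisfies (3) for some $U_1,U_2,U_3,a,c,\kappa$ with $U_1$ generating if and only if $(X,\Theta)$ is the Prym variety of an admissible pair.*

Condition (4) is open in moduli and holds for the general Prym variety [W1, D2]. The author does not know whether it can be dropped for simple $X$.

**Earlier work.** Taimanov [T] and Shiota [S2] used the Veselov–Novikov and BKP equations to characterize Prym varieties, locally or under additional assumptions. Krichever [K] gave a characterization by a linear Schrödinger equation. These results concern covers with two branch points, whose Prym varieties form a proper subfamily.

In the unramified case, Fay [F] and Beauville and Debarre [BD2] found quadrisecant planes of the Kummer variety. Debarre [D1] used a one-parameter family of such planes to characterize Prym varieties, and Grushevsky and Krichever [GK] used a symmetric pair of them. In this language (3) is a single, degenerate, quadrisecant. Its partner is (2), which we derive rather than assume. To our knowledge, no earlier characterization of the unramified case uses only one differential equation.

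Three ideas below come from earlier work. The argument of Lemma 1 is that of [BD1]. Solving Hirota equations order by order on a subvariety of $\Theta$ is the method of Arbarello and De Concini [AD]. The passage from a curve of quadrisecants to a curve of twice the minimal class follows [D1] and [W2]. The main new step is Section 3.

Sections 2–6 prove the "only if" part of the Theorem, and Section 7 proves the converse.

## 2. Another form of the first equation

We assume (4) throughout. For $\lambda=n'+Bn\in\Lambda$ we have
$$\theta(z+\lambda)=e_\lambda(z)\theta(z),\qquad e_\lambda(z+b)=e^{\chi_b(\lambda)}e_\lambda(z),\qquad \chi_b(\lambda)=-2\pi i\,n\cdot b.$$
Let $L_b$ be the line bundle with the multipliers of $\theta^b$. Put $L=L_0$ and $P_b=L_b\otimes L^{-1}$. Sections on a subvariety of $X$ are regarded as functions on its preimage in $\mathbb C^g$.

A vector $V$ gives a derivative $\partial_V$ and a class $[V]\in H^1(X,\mathcal O)$, namely the class of the cocycle $\chi_V$. The map $V\mapsto[V]$ is an isomorphism. Subscripts $1,2,3$ on functions of $z$ denote derivatives along $U_1,U_2,U_3$.

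For a generating vector $U_1$ put
$$Z=\{\theta=\theta_1=0\},\qquad Z^\circ=\{z\in Z:\ \mathrm d\theta\wedge \mathrm d\theta_1\neq0\},\qquad Z_b=\{\theta=\theta^b=0\}.$$
The following two lemmas do not use (3). They are proved in the Appendix.

**Lemma 1.** *The scheme $Z$ is normal and irreducible of dimension $g-2$, and $Z\setminus Z^\circ$ has codimension at least $3$ in $Z$. If $b$ lies in no proper algebraic subgroup of $X$, then $Z_b$ is reduced and irreducible.*

In particular, holomorphic sections on $Z^\circ$ extend to $Z$.

**Lemma 2.** *Let $b\notin\Lambda$.*

1. *Restriction gives $H^1(X,\mathcal O)\cong H^1(\Theta,\mathcal O)\cong H^1(Z^\circ,\mathcal O)$.*
2. *We have $H^0(\Theta,P_b)=0$. The spaces $H^0(\Theta,L_b)$ and $H^0(Z,L_b)$ are one-dimensional and spanned by $\theta^b$.*
3. *The space $H^0(Z,L)$ consists of the sections $\omega=\partial_V\theta+\mu\theta_{11}$, and $\omega\ne0$ when $\mu\neq0$.*
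4. *Let $\omega$ be such a section with $\mu\ne0$. If a holomorphic function $T$ on the preimage of $Z^\circ$ satisfies $T(z+\lambda)=e_\lambda\,(T+\chi_{V'}(\lambda)\,\omega)$, then $V'\in\mathbb CU_1$.*
5. *A section of $L_b\otimes L$ on $X$ that vanishes on $Z$ is a linear combination of $D_1\theta^b\cdot\theta$ and $\theta^b\theta$.*

Now suppose that (3) holds. Put
$$p=\tfrac12(\theta_{11}+\theta_2),\qquad q=\tfrac12(\theta_{11}-\theta_2),\qquad v=\tfrac13(\theta_3-\theta_{111}),$$
$$u=\sqrt{\kappa/24}\;\theta^a,\qquad w=\sqrt{\kappa/24}\;\theta^{-a}.$$
Expanding the Hirota derivatives in (3) gives
$$uw-pq=v\,\theta_1\qquad\text{on }\Theta.\tag{5}$$
By Lemma 2(3), $p$ and $q$ are nonzero sections of $L$ on the irreducible variety $Z$. Hence $\kappa\ne0$ and $a\notin\Lambda$.

The local rings of $Z^\circ$ are factorial, and $uw=pq$ on $Z$. So near each point of $Z^\circ$ we can write
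$$u=\alpha x,\qquad p=\alpha y,\qquad q=\beta x,\qquad w=\beta y,\tag{6}$$
with $\alpha,\beta,x,y$ holomorphic and $\alpha,\beta$ coprime.

## 3. A relation between the first two equations

We first show that the flow along $U_1$ deforms the factorization (6). Put
$$\dot u=u_1,\qquad \dot w=w_1,\qquad \dot p=p_1+v,\qquad \dot q=q_1+v.$$
Thus $\dot p=\frac16\theta_{111}+\frac12\theta_{12}+\frac13\theta_3$, and $\dot q$ has the opposite sign at $\theta_{12}$. On $Z$, each of $\dot u/u$, $\dot w/w$, $\dot p/p$, $\dot q/q$ increases by $\chi_{U_1}(\lambda)$ under $z\mapsto z+\lambda$.

Near a point of $Z^\circ$, choose a holomorphic vector field $\xi$ on $\Theta$ with $\xi\theta_1=1$. Along $Z$ the field $\partial_{U_1}$ is tangent to $\Theta$, and $\eta=\partial_{U_1}-\theta_{11}\xi$ is tangent to $Z$. Since $\theta_{11}=p+q$, every holomorphic function $W$ satisfies
$$W_1=\eta W+(p+q)\,\xi W\qquad\text{on }Z.\tag{7}$$
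Applying $\xi$ to (5) gives $v=w\,\xi u+u\,\xi w-q\,\xi p-p\,\xi q$ on $Z$. With $j=\xi p-\xi q$ we obtain
$$\begin{aligned}
\dot u&=\eta u+(p+q)\xi u,&\qquad \dot p&=\eta p+jp+w\,\xi u+u\,\xi w,\\
\dot w&=\eta w+(p+q)\xi w,& \dot q&=\eta q-jq+w\,\xi u+u\,\xi w.
\end{aligned}$$
Define holomorphic functions
$$\begin{aligned}
\dot\alpha&=\eta\alpha+j\alpha+\beta\,\xi u,&\qquad \dot x&=\eta x-jx+y\,\xi u,\\
\dot\beta&=\eta\beta+\alpha\,\xi w,& \dot y&=\eta y+x\,\xi w.
\end{aligned}\tag{8}$$
Substitution shows that the Leibniz rule holds for all four products in (6):
$$\dot u=\dot\alpha x+\alpha\dot x,\quad \dot p=\dot\alpha y+\alpha\dot y,\quad \dot q=\dot\beta x+\beta\dot x,\quad \dot w=\dot\beta y+\beta\dot y.$$

Consider the following two meromorphic functions on $Z$:
$$f=\frac{\dot u}u-\frac{\dot q}q=\frac{\dot\alpha}\alpha-\frac{\dot\beta}\beta,\qquad h=\frac{\dot u}u-\frac{\dot p}p=\frac{\dot q}q-\frac{\dot w}w.\tag{9}$$
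The map $z\mapsto-z$ exchanges $u$ with $w$, $p$ with $q$, $\dot u$ with $-\dot w$, and $\dot p$ with $-\dot q$. So $h$ is even.

**Lemma 3.** *One of the functions $f,h$ is constant.*

**Proof.** Compare two local choices of $\alpha,\beta,\xi$. By (9), the two functions $\dot\alpha/\alpha$ have the same difference as the two functions $\dot\beta/\beta$. This difference is holomorphic, because $\alpha$ and $\beta$ are coprime. So the functions $\dot\alpha/\alpha$ are Mittag-Leffler data on $Z^\circ$.

By Lemma 2(1), there are a vector $V$ and a meromorphic function $\Phi$ on the preimage of $Z^\circ$ such that $\Phi-\dot\alpha/\alpha$ is locally holomorphic and
$$\Phi(z+\lambda)=\Phi(z)+\chi_V(\lambda).$$
By (6) and (9), the functions $u\Phi$, $p\Phi$ and $w(\Phi-f)$ are holomorphic.

Lemma 2(4), applied to $T=p\Phi$, gives $V=\mu U_1$ for some $\mu$. Then $u\Phi-\mu\dot u$ is a holomorphic section of $L_a$. By Lemma 2(2),
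$$\Phi=\mu\,\dot u/u+\text{const}.$$

If $\mu=0$, then $\Phi$ is constant. So $wf$ is a holomorphic section of $L_{-a}$, and $f$ is constant by Lemma 2(2).

If $\mu\ne0$, then $p\dot u/u$ is holomorphic. So $ph=p\dot u/u-\dot p$ is a holomorphic section of $L$, and by Lemma 2(3)
$$ph=\partial_{V'}\theta+\mu'\theta_{11}.$$
Replacing $z$ by $-z$ gives $qh=-\partial_{V'}\theta+\mu'\theta_{11}$. The sum of these equations is $\theta_{11}h=2\mu'\theta_{11}$, so $h$ is constant. $\square$

Changing the sign of $U_2$ preserves (3) and exchanges $f$ with $h$. From now on we fix this sign so that $f$ is constant. Then (9) and the coprimality of $\alpha,\beta$ give
$$\beta\ \text{ divides }\ \dot\beta=\eta\beta+\alpha\,\xi w.\tag{10}$$

On $Z$ we have
$$(D_1^3+3D_1D_2+2D_3)\,u\cdot\theta=6(q\dot u-u\dot q)=6fuq=3f\,(D_1^2+D_2)\,u\cdot\theta.$$
By Lemma 2(5), the two outer expressions differ on $X$ by a combination of $D_1u\cdot\theta$ and $u\theta$. The resulting equation is (2) with each $D_i$ shifted by a constant. These shifts are produced by the terms $nt_i$ in $Q$, which do not affect (1). Thus:

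**Proposition 1.** *Under (4), a theta function solution of (1) with $U_1$ generating also solves (2), for a suitable sign of $U_2$ and suitable coefficients of the $nt_i$ in $Q$.*

## 4. The wave function and the spectral curve

The wave function of the Pfaff lattice is essentially $\theta^\gamma/\theta$, where $\gamma$ runs along a formal curve. We now construct this curve.

**Proposition 2.** *There are formal series $\gamma=\epsilon U_1+\frac12\epsilon^2U_2+O(\epsilon^3)$ and $\rho=1+O(\epsilon)$ such that, with $W(z)=w(z+\gamma)$,*
$$w\,\theta^\gamma=\epsilon^2\rho\,p\,W\qquad\text{on }Z.\tag{11}$$

**Proof.** On $Z$ we have $\theta^\gamma=\epsilon^2p+O(\epsilon^3)$, so (11) holds modulo $\epsilon^3$. Suppose it holds modulo $\epsilon^{n+2}$, with $n\ge1$. By (6) and coprimality, there is locally on $Z^\circ$ a series $Y$ with holomorphic coefficients such that
$$W\equiv\beta Y\pmod{\epsilon^n},\qquad \theta^\gamma\equiv\epsilon^2\rho\,\alpha Y\pmod{\epsilon^{n+2}}.\tag{12}$$
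We claim that $\beta$ divides $W$ modulo $\epsilon^{n+1}$.

On $\Theta$ we have $pW-\theta_1W_1=\frac12(D_1^2-D_2)W\cdot\theta$. Hence
$$w\theta^\gamma-\epsilon^2\rho\,(pW-\theta_1W_1)$$
is a section of $L_{\gamma-a}\otimes L$ on $\Theta$. Modulo $\epsilon^{n+2}$ it vanishes on $Z$, so it is $\theta_1$ times a section of $L_{\gamma-a}$. Applying Lemma 2(2) order by order, we find a scalar series $\zeta$ with
$$w\theta^\gamma-\epsilon^2\rho\,(pW-\theta_1W_1)\equiv\zeta\,\theta_1W\pmod{\epsilon^{n+2}}\qquad\text{on }\Theta.$$
The first two coefficients give $\zeta=\epsilon+O(\epsilon^2)$.

Apply $\xi$, restrict to $Z$, and use (7):
$$\zeta W\equiv\theta^\gamma\,\xi w+w\,\xi\theta^\gamma+\epsilon^2\rho\,(\eta W+q\,\xi W-W\xi p)\pmod{\epsilon^{n+2}}.$$
Now reduce modulo $\beta$ as well. Both $w$ and $q$ are multiples of $\beta$. By (12) and (10),
$$\zeta W\equiv\epsilon^2\rho\,Y\,(\alpha\,\xi w+\eta\beta)\equiv0\pmod{\beta,\ \epsilon^{n+2}}.$$
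Since $\zeta$ has a simple zero, the claim follows.

Thus $pW/w=\alpha W/\beta$ is holomorphic modulo $\epsilon^{n+1}$. The series $\epsilon^{-2}\theta^\gamma-\rho\,pW/w$ has the multipliers of $L_\gamma$ and vanishes modulo $\epsilon^n$. Its coefficient of $\epsilon^n$ is therefore a holomorphic section of $L$ on $Z$. By Lemma 2(3) it has the form $\partial_V\theta+\mu p$.

Replace $\gamma$ by $\gamma-\epsilon^{n+2}V$ and $\rho$ by $\rho+\mu\epsilon^n$. Then (11) holds modulo $\epsilon^{n+3}$. $\square$

Put $d=a/2$ and $\varphi=p/w=u/q=\alpha/\beta$. Note that $\varphi(-z)=1/\varphi(z)$. Let $\mathcal V\subset X$ be the closed subscheme of points $k$ for which $\theta^{k-d}$ vanishes on the polar divisor of $\varphi$ in $Z$. By (12), it contains the formal arc $k=\gamma(\epsilon)-d$.

Suppose that $V$ is tangent to $\mathcal V$ at $-d$. Then $T=\varphi\,\partial_Vw$ is holomorphic and satisfies $T(z+\lambda)=e_\lambda(T+\chi_V(\lambda)p)$. Lemma 2(4) gives $V\in\mathbb CU_1$.

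So $\mathcal V$ is a smooth curve at $-d$, with tangent $U_1$. Let $\Gamma$ be its component through this point. Since $U_1$ is generating, no translate of $\Gamma$ lies in a proper algebraic subgroup of $X$.

## 5. A relation between the wave functions

Let $\nu:N\to\Gamma$ be the normalization. The letters $k,l$ denote points of $N$, and also their lifts to $\mathbb C^g$.

For $k\ne\pm d$, the function $\varphi\,\theta^{k-d}$ is a nonzero holomorphic section of $L_{k+d}$ on $Z$. By Lemma 2(2),
$$\theta^{k+d}=C(k)\,\varphi\,\theta^{k-d}\qquad\text{on }Z.\tag{13}$$
Here $C$ is meromorphic, with multipliers $e^{\chi_a(\lambda)}$, and has no zeros or poles away from $\pm d$. By (11) it has a double zero at $-d$.

It follows that
$$F(z;k,l)=C(l)\,\theta^{k+d}\theta^{l-d}-C(k)\,\theta^{k-d}\theta^{l+d}$$
vanishes for $z\in Z$. For $k,l\ne\pm d$ and $k+l\notin\Lambda$, Lemma 2(5) gives a differential Fay identity
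$$F=E(k,l)\,D_1\theta^{k+l}\cdot\theta+E'(k,l)\,\theta^{k+l}\theta.\tag{14}$$
On $\Theta$ it reads
$$F=-E(k,l)\,\theta_1\,\theta^{k+l}.\tag{15}$$
So $E$ is antisymmetric and meromorphic, and it is holomorphic where $k,l\ne\pm d$ and $k+l\notin\Lambda$.

If $\Gamma=-\Gamma$, let $\sigma$ be the involution of $N$ induced by $-1$, and let $\Delta_\sigma\subset N\times N$ be its graph. Otherwise put $\Delta_\sigma=0$. Let $\Delta$ be the diagonal.

**Lemma 4.** *Away from the curves $k=\pm d$ and $l=\pm d$, the divisor of $E$ is $\Delta-\Delta_\sigma$.*

**Proof.** By antisymmetry it suffices to consider curves in $N\times N$ on which $k$ is not constant. Take a very general point $(k,l)$ of such a curve, with $l\neq\pm d$. There are only countably many algebraic subgroups of $X$, so $Z_{k+d}$ is reduced and irreducible by Lemma 1. The function $\theta^{k-d}$ does not vanish on $Z_{k+d}$, because $H^0(\Theta,P_{-a})=0$.

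Suppose $F(\,\cdot\,;k,l)$ vanishes on $\Theta$. Then $\theta^{l+d}$ vanishes on $Z_{k+d}$. So $\theta^{l+d}/\theta^{k+d}$ is a nonzero section of $P_{l-k}$ on $\Theta$, and $l=k$. By (15), only $\Delta$ and $\Delta_\sigma$ can occur in the divisor.

Along $\Delta_\sigma$ the restriction of $F$ to $\Theta$ is nonzero, while that of $\theta^{k+l}$ vanishes to first order. So $E$ has a simple pole there.

Along $\Delta$ we have $F=0$. Suppose that $\partial F/\partial l$ also vanishes on $\Theta$ at $l=k$, and let $V\neq0$ be the tangent to $\Gamma$ at $k$. Then $\partial_V\theta^{k+d}$ vanishes on $Z_{k+d}$. Hence $\partial_V\theta^{k+d}/\theta^{k+d}$ is holomorphic on the preimage of $\Theta$, with periods $\chi_V$. This contradicts Lemma 2(1). $\square$

Let $\nu_*:JN\to X$ be the homomorphism induced by $\nu$. It is surjective because $\Gamma$ generates $X$. Its transpose $\nu^t:X\to JN$ is $b\mapsto\nu^*P_{-b}$.

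As a function of $(k,l)$, $F$ is a meromorphic section of $\nu^*L_{z+d}\boxtimes\nu^*L_{z+d}$. If $\Gamma=-\Gamma$, then (15) and Lemma 4 show that $\nu^*L_l\otimes\mathcal O(l-\sigma l)$ does not depend on $l$. This says that
$$\nu^t\nu_*=1-\sigma.\tag{16}$$
If $\Gamma\ne-\Gamma$, the same argument gives $\nu^t\nu_*=1$. Then $(X,\Theta)$ is the Jacobian of $N$. This contradicts (4), since Jacobians have $\dim\operatorname{Sing}\Theta\ge g-4$.

So (16) holds. Together with $\nu_*\sigma=-\nu_*$ it gives $\nu_*\nu^t=2$. Thus:

**Proposition 3.** *The map $\nu^t$ is an isogeny from $X$ onto $\mathrm{Pr}=(1-\sigma)JN$. It pulls the polarization of $JN$ back to $2\Theta$, and $\deg\nu^*L=2g$.*

If $\sigma$ has no fixed points, the polarization of $JN$ restricts on $\mathrm{Pr}$ to twice a principal one [M]. Then $\nu^t$ is an isomorphism of principally polarized abelian varieties, and we are done.

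## 6. The fixed points of the involution

Suppose that the set $R$ of fixed points of $\sigma$ has $2m>0$ elements. Proposition 3 alone allows quotients of Prym varieties that do not come from admissible pairs [W2]. We exclude them by using (14) once more.

Let $\pi:N\to N_0=N/\sigma$, and let $g_0$ be the genus of $N_0$. Then $g=g_0+m-1$, and $N$ has genus $g+g_0$. The set $\nu(R)$ consists of $2$-torsion points, so it avoids $\pm d$. Let $s$ be its cardinality, and choose $R'\subset R$ mapping bijectively onto it.

**The behaviour at $\pm d$.** Replacing $z$ by $-z$ in (13) gives $C(-k)=1/C(k)$, so $C$ has a double pole at $d$. Put $K=E'/E$. For $k\ne\pm d$, expansion of (14) and (15) gives
$$\begin{aligned}
l=\gamma-d:&\quad F=-C(k)\,\theta^{k-d}(\theta+\epsilon\theta_1)+O(\epsilon^2),& E&=\epsilon\,C(k)+O(\epsilon^2),& K&=-\epsilon^{-1}+O(1);\\
l=d-\gamma:&\quad F/C(l)=\theta^{k+d}(\theta-\epsilon\theta_1)+O(\epsilon^2),& E/C(l)&=\epsilon+O(\epsilon^2),& K&=\epsilon^{-1}+O(1).
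\end{aligned}$$

By Lemma 4, $F/E$ is holomorphic for $k,l\neq\pm d$. By (14), so is $K$. Also $K(k,l+\lambda)=K(k,l)-\chi_{U_1}(\lambda)$. Hence, for $r,r'\in R$, the difference $K(r,l)-K(r',l)$ is a holomorphic function of $l\in N$. It is therefore constant.

For $r\in R$ put
$$\psi_r(z,l)=E(r,l)\,\theta(z+r+l).$$
On $\{r\}\times N$ the contributions of $\Delta$ and $\Delta_\sigma$ cancel. So $E(r,\cdot)$ has a simple zero at $-d$, a simple pole at $d$, and no other zeros or poles. Hence $\psi_r(z,\cdot)$ is a holomorphic section of
$$M_z=\nu^*L_{z+d}\otimes\mathcal O\big((d)-(-d)\big),$$
a line bundle of degree $2g$ on $N$. Equation (14) becomes
$$F(z;r,l)=\theta^2\,\big(\partial_{U_1}+K(r,l)\big)\frac{\psi_r}{\theta}.\tag{17}$$

**Lemma 5.** *For general $z$, the sections $\psi_r(z,\cdot)$ with $r\in R'$ are linearly independent.*

**Proof.** Otherwise take a minimal subset of $R'$ that is dependent for all $z$, and fix an element $r_0$ of it. The subset has at least two elements. There is a unique relation
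$$\sum_r\mu_r(z)\,\psi_r(z,l)=0,\qquad\mu_{r_0}=1.$$
By Cramer's rule and minimality, $\mu_r$ is a nonzero meromorphic section of $P_{r_0-r}$ on $X$.

Let $\kappa_r$ be the constant $K(r,\cdot)-K(r_0,\cdot)$. By (17),
$$\sum_r\mu_rF(z;r,l)=\theta\sum_{r\ne r_0}(\kappa_r\mu_r-\partial_{U_1}\mu_r)\,\psi_r(z,l).$$
The left side has the form $A(z)\,C(l)\,\theta^{l-d}+A'(z)\,\theta^{l+d}$. The right side vanishes at $l=-d$, so $A'=0$. It has at most a simple pole at $l=d$, so $A=0$. By minimality,
$$\partial_{U_1}\mu_r=\kappa_r\mu_r.$$

Each component of the divisor of $\mu_r$ is therefore invariant under the flow of $U_1$. Since $U_1$ is generating, this divisor is empty. So $P_{r_0-r}$ is trivial and $\nu(r)=\nu(r_0)$, a contradiction. $\square$

For general $z$ we have $h^1(M_z)=0$. Indeed, the bundles $\omega_N\otimes M_z^{-1}$ have degree $2g_0-2$. They form a family of dimension $g$ with constant norm to $N_0$. The effective divisors of this degree with norm in a fixed class form a family of dimension at most $g_0-1<g$.

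Riemann–Roch now gives $h^0(M_z)=m$. By Lemma 5,
$$s\le m.\tag{18}$$

**The pairing of the fixed points.** The map $\nu_*$ induces an isogeny $JN/\pi^*JN_0\to X$, which is dual to $\nu^t:X\to\mathrm{Pr}$. By (16), the composite of these two isogenies has kernel
$$G=\ker(1-\sigma)/\pi^*JN_0.$$
This group has order $2^{2m-2}$ and is generated by the differences of points of $R$ [M, §3]. Dual isogenies have equal degree, so $\nu_*(G)$ has order $2^{m-1}$.

Fix $r_0\in R'$. The group $\nu_*(G)$ is generated by the $s-1$ elements $\nu(r)-\nu(r_0)$, where $r\in R'\setminus\{r_0\}$. By (18), these are linearly independent over $\mathbb F_2$.

The ramification divisor is linearly equivalent to a pull-back from $N_0$, and so is $2m\,r_0$. Hence
$$\sum_{r\in R}\big(\nu(r)-\nu(r_0)\big)=0.$$
Since $|R|$ is even, it follows that every fibre of $R\to\nu(R)$ has an even number of points.

Split $R$ into pairs with equal image and glue each pair to a node. This gives an admissible pair $(\tilde C,\sigma)$ through which $\nu$ factors. By [B, §§2–3], its Prym variety $(1-\sigma)J\tilde C$ is an abelian variety of dimension $g$, and the polarization of $JN$ pulls back on it to twice its principal polarization.

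The homomorphism $X\to J\tilde C$ given by pulling back $P_{-b}$ has connected anti-invariant image. So it maps $X$ into this Prym variety. By Proposition 3 it preserves the principal polarizations, and is therefore an isomorphism. This proves the "only if" part of the Theorem.

## 7. The converse and an example

Let $X$ be the Prym variety of an admissible pair, and assume (4). Normalize the Abel–Prym curve in $X$ so that $\sigma$ acts on it as $-1$, and put $\Pi(b)=\theta^b\theta^{-b}$.

The quadrisecant identity [F, BD2] states that, for $k_1,\dots,k_4$ on a lift of this curve, the four functions
$$\Pi\big(\tfrac12(k_1\pm k_2\pm k_3\pm k_4)\big)\qquad\text{with an even number of minus signs}$$
are linearly dependent. It is proved for unramified covers. Linear dependence is a closed condition, so it persists at smooth points of admissible pairs.

Let $k(\epsilon)$ be a local parametrization at a very general point. The curve generates $X$, so $U_1=k'(0)$ is generating and $a=2k(0)\notin\Lambda$. Put $U_2=k''(0)$ and $U_3=\frac12k'''(0)$.

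Letting $k_3\to k_1$ and $k_4\to k_2$ gives a linear dependence among
$$\theta^2,\qquad D_{k_1'}D_{k_2'}\theta\cdot\theta,\qquad \Pi(k_1-k_2),\qquad \Pi(k_1+k_2).$$
Take $k_1=k(\epsilon/2)$ and $k_2=k(-\epsilon/2)$. Taylor expansion gives
$$\Pi(k_1-k_2)-\theta^2-\tfrac12\epsilon^2D_{k_1'}D_{k_2'}\theta\cdot\theta=\tfrac1{24}\epsilon^4\,(D_1^4+3D_2^2-4D_1D_3)\,\theta\cdot\theta+O(\epsilon^6).$$
In the limit we obtain a linear dependence among
$$\theta^2,\qquad D_1^2\theta\cdot\theta,\qquad \Pi(a),\qquad (D_1^4+3D_2^2-4D_1D_3)\,\theta\cdot\theta.$$

The first two functions are independent and vanish on $Z$. The third does not vanish on $Z$, by Lemmas 1 and 2. So the fourth has a nonzero coefficient. Adding a multiple of $U_1$ to $U_3$ absorbs the term $D_1^2\theta\cdot\theta$ and gives (3). The Theorem is proved. $\square$

**Example.** The two assumptions of the Theorem cannot both be omitted. As in [BD2], let $X$ contain an elliptic curve of degree $2$ with respect to $\Theta$. For $b$ on this curve the functions $\Pi(b)$ span a space of dimension at most three, because $2\Theta$ has degree four there and $\Pi$ is even. Hence (3) has a solution with $U_1$ tangent to the curve and $U_2=0$. Such varieties depend on $1+g(g-1)/2$ moduli. For $g\ge7$ this exceeds the dimension $3g$ of the Prym locus.

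## 8. Outlook

The full strength of (4) is needed only to solve the Mittag-Leffler problem in Lemma 3. If $Z$ is singular in codimension two, that problem can have a local obstruction. Excluding it would be the first step towards removing (4) for simple abelian varieties.

It would also be interesting to treat the lowest equation of the two-sided hierarchy of [LO] in the same way.

## Appendix

### A.1. Proof of Lemma 1

Let $\iota:Y\to X$ be a nonconstant map from a smooth complete curve. The homomorphism $b\mapsto\iota^*P_b$ is nonzero. Its kernel is a proper algebraic subgroup with tangent space $\{V:\iota^*[V]=0\}$. Hence $\iota^*[U_1]\neq0$.

The divisor $\Theta$ is connected, and by (4) it is normal and irreducible. Suppose that $Z\setminus Z^\circ$ has a component of dimension at least $g-4$. By (4), a general linear section of this component is a complete curve avoiding $\operatorname{Sing}\Theta$.

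On the normalization $Y$ of this curve we have $\mathrm d\theta_1=\mu\,\mathrm d\theta$, where $\mu$ is holomorphic and $\mu(z+\lambda)=\mu(z)+\chi_{U_1}(\lambda)$. Thus $\iota^*[U_1]=0$, a contradiction.

So $\dim(Z\setminus Z^\circ)\le g-5$. It follows that $Z$ is a local complete intersection of dimension $g-2$, smooth in codimension two, and hence normal. It is connected because it is an ample divisor on $\Theta$.

The same argument applies to $Z_b$. On a complete curve in the tangency locus that avoids the singular loci of both divisors, we have $\mathrm d\theta^b=\mu\,\mathrm d\theta$. Here $\mu$ trivializes $\iota^*P_b$. Then $b$ lies in a proper algebraic subgroup, contrary to the assumption. $\square$

### A.2. Proof of Lemma 2

For a line bundle $M$ on $X$ we use the exact sequences
$$0\to M\otimes L^{-1}\xrightarrow{\ \theta\ }M\to M|_\Theta\to0,\qquad 0\to (M\otimes L^{-1})|_\Theta\xrightarrow{\ \theta_1\ }M|_\Theta\to M|_Z\to0.$$
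Denote their coboundary maps by $\delta_\Theta$ and $\delta_Z$. Up to sign, these commute with cup product by classes in $H^*(X,\mathcal O)$.

The bundle $P_b$ has no cohomology on $X$, and the inverse of an ample bundle has cohomology only in degree $g$. So for $i\le2$,
$$H^i(\Theta,P_b)=0,\qquad H^i(\Theta,L^{-1})=0,\qquad H^i(\Theta,\mathcal O)=H^i(X,\mathcal O).$$
This gives part 2, and also $H^1(Z,\mathcal O)=H^1(\Theta,\mathcal O)$.

Removing an analytic subset of codimension at least three from a Cohen–Macaulay space does not change $H^1(\mathcal O)$ [Sc]. With Lemma 1 this gives part 1.

For part 3, note that $\delta_\Theta(\partial_V\theta)=[V]$, so $H^0(\Theta,L)$ consists of the sections $\partial_V\theta$. On $\Theta$ we have
$$\theta_{11}(z+\lambda)=e_\lambda\big(\theta_{11}+2\chi_{U_1}(\lambda)\theta_1\big).$$
Hence $\delta_Z\omega=2\mu[U_1]$.

Any class in the image of $\delta_Z:H^0(Z,L)\to H^1(\Theta,\mathcal O)$ is annihilated by $\theta_1$. Applying $\delta_\Theta$, we see that its cup product with $[U_1]$ is zero. Since $H^*(X,\mathcal O)$ is an exterior algebra, the image of $\delta_Z$ is $\mathbb C[U_1]$. This proves part 3.

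In part 4, the function $T$ extends to the preimage of $Z$ by normality. Its existence says that $[V']\cup\omega=0$ in $H^1(Z,L)$. Applying $\delta_Z$ gives $[V']\cup[U_1]=0$, so $V'\in\mathbb CU_1$.

In part 5, the restriction of the section to $\Theta$ is a multiple of $\theta_1\theta^b$, by part 2. After adding a multiple of $D_1\theta^b\cdot\theta$, the section vanishes on $\Theta$. It is then a multiple of $\theta^b\theta$. $\square$
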